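\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\def\PP{{\mathbf P}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\OO{{\mathcal O}}
\def\F{{\mathcal F}}
\def\I{{\mathcal I}}
\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}
\def\XX{{\mathbf X}}

\theoremstyle{plain}
\newtheorem*{introtheorem}{Theorem}
\newtheorem*{introcorollary}{Corollary}
\newtheorem*{introconjecture}{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Syzygies of abelian varieties and degrees of curves]
{\bf Syzygies of abelian varieties and degrees of curves: bounds independent of the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{\bf Abstract}

Let $A$ be an ample line bundle on a complex abelian variety, having degree at least $e$ on every curve. We show that $A^k$ satisfies property $N_p$ for $p\le (e-\varepsilon)k$, provided that $k$ exceeds a constant which depends only on $e$ and $\varepsilon$. In particular the constant is independent of the dimension. The coefficient $e$ is optimal. For line bundles of $M$-regularity index $m$, it follows that the bound $k\ge p+3-m$ conjectured by Pareschi and Popa can be replaced by $k\ge p/(m+1)+o(p)$, uniformly over all abelian varieties. The main tool is a Nullstellensatz with exponent independent of the dimension, which is derived from the group law and the torsion points.

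\section{\bf Introduction}

The subject of this paper is the following question. Given an ample line bundle $A$ on an abelian variety, for how many steps are the syzygies of the embedding by $A^k$ linear? We determine the answer to first order in $k$, with an error that does not depend on the variety or on its dimension. We work over $\CC$.

Recall from \cite{green} that a very ample line bundle satisfies property $N_p$ if it is normally generated and the first $p$ steps of the minimal resolution of its section ring are linear. The main known criteria are collected in the next statement.

\begin{introtheorem}
Let $A$ be an ample line bundle on an abelian variety $X$ of dimension $g$.

\noindent
(1) (Koizumi \cite{koizumi}, Kempf \cite{kempf}) $A^k$ satisfies $N_0$ for $k\ge 3$, and $N_1$ for $k\ge 4$.

\noindent
(2) (Lazarsfeld's conjecture, proved by Pareschi \cite{pareschi}) $A^k$ satisfies $N_p$ for $k\ge p+3$.

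\noindent
(3) (Pareschi--Popa \cite{pp2}) If $A$ has no base divisor and $p\ge 1$, then $k\ge p+2$ suffices.

\noindent
(4) (Lazarsfeld--Pareschi--Popa \cite{lpp}) $A^k$ satisfies $N_p$ if its Seshadri constant exceeds $(p+2)g$.

\noindent
(5) (Jiang--Pareschi \cite{jp}, Caucci \cite{caucci}) $A^k$ satisfies $N_p$ for $k>(p+2)\beta(A)$, where $\beta(A)\le 1$ is the basepoint-freeness threshold.
\end{introtheorem}

Ito \cite{ito} showed that for $p\geq 1$ equality may be allowed in (5) under an $M$-regularity hypothesis, which recovers (3). These criteria share a limitation. Since $\beta(A)\ge h^0(A)^{-1/g}$ and the Seshadri constant of $A$ is at most $(g!\,h^0(A))^{1/g}$, none of them reaches beyond $p=k\cdot h^0(A)^{1/g}$. For a principal polarization they give nothing more than (2). In large dimension they give little more, unless $h^0(A)$ is exponential in $g$.

Pareschi and Popa predicted that conditions of a different kind should improve (2) in all dimensions. They defined the \emph{$M$-regularity index} $m(A)$ as the largest $l$ such that $A\otimes \mathfrak m_{x_1}\cdots \mathfrak m_{x_l}$ is $M$-regular for all, not necessarily distinct, points $x_1,\dots,x_l\in X$.

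\begin{introconjecture}[\cite{pp2}]
If $m(A)\ge m$ and $p\ge m$, then $A^k$ satisfies $N_p$ for $k\ge p+3-m$.
\end{introconjecture}

\noindent
Statements (2) and (3) are the cases $m=0$ and $m=1$. We will see that for large $p$ the gain over (2) is in fact multiplicative. The relevant invariant is the minimal degree of a curve,
$$\delta(A):=\min\{A\cdot C~|~C\subset X \text{ an integral curve}\}.$$

\begin{introtheorem}
For every integer $e\ge 1$ and every $\varepsilon>0$ there is an integer $k_0(e,\varepsilon)$ with the following property. Let $A$ be an ample line bundle on an abelian variety of arbitrary dimension, with $\delta(A)\ge e$. If $k\ge k_0(e,\varepsilon)$, then $A^k$ satisfies $N_p$ for all $p\le (e-\varepsilon)k$.
\end{introtheorem}

\noindent
The coefficient is optimal for every $(X,A)$, because $A^k$ fails $N_p$ for $p=\delta(A)k-2$. Two elementary lower bounds for $\delta(A)$ then give:

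\begin{introcorollary}
(a) If $m(A)\ge m$ and $k\ge k_0(m+1,\varepsilon)$, then $A^k$ satisfies $N_p$ for $p\le (m+1-\varepsilon)k$.

\noindent
(b) For every $C$ there is $k_1(C)$ such that the conjecture above holds whenever $k\ge k_1(C)$ and $m\le Ck$.

\noindent
(c) If $X$ is simple of dimension at least $e$, $A$ is any ample line bundle and $k\ge k_0(e,\varepsilon)$, then $A^k$ satisfies $N_p$ for $p\le (e-\varepsilon)k$.
\end{introcorollary}

\noindent
An elliptic curve with a line bundle of degree $m+1$ shows that the coefficient in (a) cannot be increased. Part (c) applies to principal polarizations, for which $m(A)=0$ and $\beta(A)=1$. We do not prove the conjecture in full: our method says nothing about the values of $k$ outside the range in (b), and it gives no explicit value for $k_0$.

The proof starts from a simple observation. If $X$ has no curves of small degree, then a linear space of small dimension meets $X$ in a bounded number of points. By the Nullstellensatz, a determinantal ideal on a power $X^s$ therefore contains some power of the ideal of the diagonals. Exponents of this kind usually grow with the dimension. For example, $g+1$ general sections of a very ample line bundle have no common zero, but the ideal they generate misses some sections of degree $g+1$. The central result of the paper, Theorem \ref{null}, says that in our situation the exponent is bounded independently of $X$. A sequence of counterexamples would have a limit containing a curve of small degree. Enough of the group law survives in the limit to place this curve in the linear span of finitely many torsion points. Since all functions on the $n$-torsion subgroup are given by forms of degree bounded in terms of $n$, the curve can then be brought back to an actual abelian variety.

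The use of sequences of forms of bounded degree is borrowed from the proof by Erman, Sam and Snowden \cite{ess} of Stillman's conjecture, a theorem of Ananyan and Hochster \cite{ah}. To pass from Theorem \ref{null} to syzygies we multiply Koszul cycles, as Bruns, Conca and R\"omer \cite{bcr} do for Veronese rings. We finish with the tensor product theorem of \cite{pp3}, used as in \cite{caucci}.

Section 2 contains background and two lemmas on polynomial rings. In Section 3 we compare $\delta(A)$ with $m(A)$ and prove the optimality statement. Section 4 is devoted to the uniform Nullstellensatz, and Section 5 to the results on syzygies.

\section{\bf Background and preliminary results}

\subsection*{\bf Kernel bundles and multiplication maps.}
Let $A$ be an ample line bundle on an abelian variety $X$. The letters $\alpha,\alpha'$ denote elements of ${\rm Pic}^0(X)$. A coherent sheaf $\F$ is $IT_0$ if $H^i(\F\otimes\alpha)=0$ for all $i>0$ and all $\alpha$. It is \emph{$M$-regular} if for each $i>0$ this vanishing holds outside a subset of codimension $>i$. An $M$-regular sheaf is \emph{continuously globally generated}: the evaluation maps $H^0(\F\otimes\alpha)\otimes\alpha^{-1}\to\F$, with $\alpha$ in any non-empty open set, are jointly surjective (\cite{pp1}, Proposition 2.13).

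\begin{theorem}\label{known}
(a) (\cite{bl}, Proposition 7.3.4) For $a\ge 2$ and $b\ge 3$ the map $H^0(A^a\otimes\alpha)\otimes H^0(A^b\otimes\alpha')\to H^0(A^{a+b}\otimes\alpha\otimes\alpha')$ is surjective.

\noindent
(b) (\cite{pp3}, Proposition 3.1) The tensor product of two $IT_0$ sheaves, one of which is locally free, is $IT_0$.

\noindent
(c) (\cite{pp3}; see also \cite{ito}, Theorem 1.1(3)) If $E$ and $F$ are locally free, and $E\otimes A^{-2}$ and $F\otimes A^{-2}$ are $M$-regular, then $H^0(E)\otimes H^0(F)\to H^0(E\otimes F)$ is surjective.
\end{theorem}

For a globally generated line bundle $L$, let $M_L$ be the kernel of $H^0(L)\otimes\OO_X\to L$. A very ample $L$ satisfies $N_p$ as soon as
\begin{equation}\label{criterion}
H^1(\Lambda^iM_L\otimes L^l)=0\quad\text{for } 1\le i\le p+1,\ l\ge 1
\end{equation}
(see \cite{pp2}, \S6). We put
$$V_k=H^0(A^k),\qquad M_k=M_{A^k},\qquad G_k=\ker(V_k\otimes V_4\to V_{k+4}).$$
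By Theorem \ref{known}(a), $M_k\otimes A^2$ is $IT_0$ for $k\ge 3$.

\begin{lemma}\label{generation}
Let $k\ge 4$, $b\ge 3$ and $n\geq 1$. The following maps are surjective:

\noindent
(a) $V_b\otimes G_k\to G_{k+b}$, given by multiplication on the factor $V_k$;

\noindent
(b) $G_k^{\otimes n}\otimes H^0(A^b\otimes\alpha)\to H^0(\Lambda^nM_k\otimes A^{4n+b}\otimes\alpha)$.
\end{lemma}

\begin{proof}
For (a), write $G_k=H^0(M_4\otimes A^k)$ and apply Theorem \ref{known}(c). For (b), write $G_k=H^0(M_k\otimes A^4)$. Repeated use of Theorem \ref{known}(b) and (c) gives the statement with $M_k^{\otimes n}$ in place of its direct summand $\Lambda^nM_k$.
\end{proof}

\begin{lemma}\label{pullback}
Let $\psi:Y\to Y'$ be a surjective homomorphism of abelian varieties, $\F$ an $IT_0$ sheaf on $Y'$, and $L$ an ample line bundle on $Y$. Then $H^i(\psi^*\F\otimes L)=0$ for $i>0$.
\end{lemma}

\begin{proof}
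The map $\psi$ is flat and $L$ has no higher cohomology on its fibers. Hence $R\psi_*L=\psi_*L$ is locally free and $IT_0$. Apply the projection formula and Theorem \ref{known}(b).
\end{proof}

\subsection*{\bf Two lemmas on polynomial rings.}
We write $S^\ell U$ for the symmetric powers of a finite-dimensional vector space $U$. The constants below are independent of $U$ for a standard reason: a polynomial functor whose Schur constituents have at most $n$ rows is zero if it vanishes on $\CC^n$.

\begin{lemma}\label{descent}
For every $n$ there is $\ell_1$ such that, for all $U$, the space $(S^{\ell_1}U)^{\otimes n}$ is spanned by the subspaces $u^{\otimes n}\cdot (S^{\ell_1-1}U)^{\otimes n}$ with $u\in U$.
\end{lemma}

\begin{proof}
By Pieri's rule the constituents of the quotient have at most $n$ rows, so we may take $U=\CC^n$. The sections $u^{\otimes n}$ of $\OO(1,\dots,1)$ have no common zero on $(\PP^{n-1})^n$, and Serre vanishing applies.
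\end{proof}

Let $S$ be a graded algebra generated by $S_1$. For $u\in S_1$, let $u^{(i)}\in S^{\otimes r}$ be the copy of $u$ in the $i$-th factor. We denote by $D_h\subset S^{\otimes r}$ the ideal generated by all the $h\times h$ determinants $\det(u_a^{(i_b)})_{1\le a,b\le h}$. We denote by $I_{il}$ the ideal generated by the elements $u^{(i)}v^{(l)}-v^{(i)}u^{(l)}$, with $u,v\in S_1$.

\begin{lemma}\label{alternating}
Given $h,s\ge 2$ and $N\ge 1$, there exist $r\ge\max(h,s)$ and $\ell_0$ with the following property. For all $U$ and all $\ell\ge \ell_0$, every alternating element of $(S^\ell U)^{\otimes r}$ lies in the ideal
$$D_h+\sum_{T\subset\{1,\dots,r\},\ |T|=s}\ \ \prod_{i,l\in T,\ i<l}I_{il}^N\ \subset\ {\rm Sym}(U)^{\otimes r}.$$
\end{lemma}

\begin{proof}
By the Cauchy formula, the constituents of ${\rm Sym}(U)^{\otimes r}/D_h$ have fewer than $h$ rows. So we may take $U=\CC^h$, and in this case we will not need $D_h$. Put $Y=\PP^{h-1}$. On $Y^r$ consider the ideal sheaves
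$${\mathcal C}_T=\prod_{i,l\in T,\ i<l}\I_{il}^N,\qquad {\mathcal C}_a=\sum_{|T|=a}{\mathcal C}_T,$$
so that $\OO={\mathcal C}_1\supset\dots\supset{\mathcal C}_s$. The sheaf ${\mathcal C}_a/{\mathcal C}_{a+1}$ is an equivariant quotient of $\bigoplus_{|T|=a}{\mathcal G}_T$, where
$${\mathcal G}_T={\mathcal C}_T\otimes\Bigl(\OO\Big/\sum_{l\notin T}\prod_{i\in T}\I_{il}^N\Bigr).$$
By Serre vanishing it is enough to find $r$ such that, for $|T|<s$ and all $\ell$, no non-zero section of ${\mathcal G}_T(\ell,\dots,\ell)$ is alternating in the variables outside $T$.

Let $Z_a\subset Y^a\times Y$ be defined by $\prod_{i\le a}\I_{i,a+1}^N$. It is finite over $Y^a$. Let ${\mathcal Q}$ be the direct image on $Y^a$ of $\OO_{Z_a}(0,\dots,0,\ell)$. The direct image of ${\mathcal G}_T(\ell,\dots,\ell)$ on $Y^T=Y^a$ is ${\mathcal C}_T(\ell,\dots,\ell)\otimes{\mathcal Q}^{\otimes(r-a)}$, and its alternating part is ${\mathcal C}_T(\ell,\dots,\ell)\otimes\Lambda^{r-a}{\mathcal Q}$. This vanishes once $r-a$ exceeds the lengths of all fibers of $Z_a\to Y^a$. These lengths are bounded in terms of $h$, $s$ and $N$.
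\end{proof}

\section{\bf The $M$-regularity index and degrees of curves}

This section relates $\delta(A)$ to the other quantities in the introduction. We denote by $\tilde C$ the normalization of an integral curve $C$.

\begin{proposition}\label{degrees}
(a) $\delta(A)\ge m(A)+1$.

\noindent
(b) If every non-zero abelian subvariety of $X$ has dimension at least $e$, then $\delta(A)\ge e$.
\end{proposition}

\begin{proof}
(a) Put $m=m(A)$ and suppose that $A\cdot C\le m$. Choose distinct smooth points $x_1,\dots,x_m,y$ on $C$. By continuous global generation, for a dense set of $\alpha$ there is a section of $A\otimes\alpha$ vanishing at all the $x_i$ but not at $y$. For these $\alpha$ the pullback of $A\otimes\alpha$ to $\tilde C$ is $\OO(\sum x_i)$. Thus ${\rm Pic}^0(X)\to{\rm Pic}^0(\tilde C)$ is zero. This is impossible, since its dual $J(\tilde C)\to X$ is not.

(b) This is well known. We may assume that $C$ passes through the origin and generates $X$, so that ${\rm Pic}^0(X)\to{\rm Pic}^0(\tilde C)$ has finite kernel. The general translates of a divisor in $|A|$ then cut out on $\tilde C$ a family of effective divisor classes of dimension $\dim X$. Their degree is therefore at least $\dim X$.
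\end{proof}

\begin{proposition}\label{sharp}
For $k\ge 3$, the line bundle $A^k$ does not satisfy $N_p$ for $p=\delta(A)k-2$.
\end{proposition}

\begin{proof}
Embed $X$ by $A^k$, and let $\Pi$ be a linear space of minimal dimension containing a curve of $X$. Then $\dim(X\cap\Pi)=1$. As $X$ contains no rational curves, $\dim\Pi\le\delta(A)k-1$. A general hyperplane of $\Pi$ thus has dimension at most $p$, and it meets $X$ in a finite scheme of length at least $p+2$. Under $N_p$, such an intersection has length at most $p+1$ (\cite{eghp}, Theorem 1.1).
\end{proof}

\section{\bf A uniform Nullstellensatz on abelian varieties}

Throughout this section we fix integers $e\ge 1$ and $j>4e$, and we put
\begin{equation}\label{constants}
c=4j,\qquad h=4e(j-4e),\qquad s=j^h.
\end{equation}

\begin{theorem}{\bf (Uniform Nullstellensatz.)}\label{null}
There is an integer $N=N(e,j)$ with the following property. Let $A$ be an ample line bundle on an abelian variety, with $\delta(A)\ge e$, and let $S=\bigoplus_{l\geq 0}V_{cl}$. Then in $S^{\otimes s}$ we have
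$$\prod_{1\le i<l\le s}I_{il}^N\subset D_h.$$
\end{theorem}

The proof takes up the whole section. Suppose that the statement is false, and for each $\nu\ge 1$ choose a pair $(X_\nu,A_\nu)$ which violates it with $N=\nu$. After a translation $A_\nu$ is symmetric. Put
$$B_\nu=A_\nu^4,\qquad R_\nu=\bigoplus_{l\ge 0}H^0(B_\nu^l),\qquad P_\nu=R_\nu^{\otimes s}.$$
The ideal $\prod I_{il}$ is generated by a space of elements of $P_\nu$ which have degree $j(s-1)$ in each variable and vanish on all the diagonals. The $\nu$-th power of this space is spanned by $\nu$-th powers of its elements. Moreover $S^{\otimes s}$ is a direct summand of $P_\nu$ as an $S^{\otimes s}$-module. So this space contains an element $\Delta_\nu$ with
\begin{equation}\label{bad}
\Delta_\nu^\nu\notin D_hP_\nu.
\end{equation}

\subsection*{\bf Generalized vectors.}
For the rest of the section, a \emph{space} $W$ is a sequence $(W_\nu)$ of finite-dimensional complex vector spaces. Elements of spaces, linear maps, duals and tensor products are understood term by term, and we usually drop the index $\nu$. Degrees and other integers are always independent of $\nu$. The dimensions of the $W_\nu$ need not be bounded.

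Let $\cP(W)$ be the set of sequences $w_\nu\in W_\nu\otimes P_\nu$ whose degrees are bounded. Then $\cP=\cP(\CC)$ is a ring and $\cP(W)$ is a $\cP$-module. Let ${\mathcal D}\subset\cP$ be the ideal of sequences with all terms in $D_hP_\nu$. By (\ref{bad}), the element $\Delta=(\Delta_\nu)$ is not nilpotent modulo ${\mathcal D}$. We can therefore fix a homomorphism to an algebraically closed field of characteristic zero
$$\phi:\cP\to\Omega,\qquad \phi({\mathcal D})=0,\qquad \phi(\Delta)\ne 0.$$

\begin{definition}
Put $\widetilde W=\cP(W)\otimes_{\cP}\Omega$. An element of $\widetilde W$ is \emph{null} if it pairs to zero with all of $\widetilde{W^\vee}$. We denote by $W_\Omega$ the quotient of $\widetilde W$ by the null elements.
\end{definition}

\noindent
This imitates the quotient of a tensor category by its negligible morphisms. Every element of $W$ defines an element of $W_\Omega$. We will use the following properties.

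\smallskip
\noindent
(G1) $W\mapsto W_\Omega$ is an additive functor to $\Omega$-vector spaces, and $\CC_\Omega=\Omega$. Since subspaces have complements, this functor is exact. In particular it respects inclusions, finite sums and finite intersections of subspaces.

\noindent
(G2) Multiplication in $P$ induces natural, associative and commutative products $W_\Omega\otimes_\Omega W'_\Omega\to (W\otimes W')_\Omega$, and hence also contractions. To see that they are well defined, let $w$ be null. For $\tau\in\widetilde{W^\vee\otimes W'^\vee}$ we have $\langle w\otimes w',\tau\rangle=\langle w,\tau(w')\rangle=0$, so $w\otimes w'$ is null.

\noindent
(G3) The pairing $W_\Omega\times (W^\vee)_\Omega\to\Omega$ is non-degenerate. Thus a finite independent set in $W_\Omega$ has a dual set in $(W^\vee)_\Omega$. Contracting with it shows that the products in (G2) are injective.

\subsection*{\bf Generalized points.}
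Let $R_l$ be the space $(H^0(B_\nu^l))_\nu$. Put $U=R_1$ and $Q=\ker(U\otimes U\to R_2)$. We regard $R_l^\vee$ as a subspace of $(U^\vee)^{\otimes l}$, we write $x^l$ for $x^{\otimes l}$, and $\PP(\cdot)$ denotes the space of lines.

\begin{definition}
$\XX$ is the set of points $[x]\in\PP((U^\vee)_\Omega)$ such that $x^l\in (R_l^\vee)_\Omega$ for all $l$. A \emph{morphism} from an $\Omega$-variety to $\XX$ is a morphism to $\PP(\Pi)$ with image in $\XX$, for some finite-dimensional subspace $\Pi\subset (U^\vee)_\Omega$. A \emph{curve} in $\XX$ is an integral projective curve in some such $\PP(\Pi)$ which is contained in $\XX$.
\end{definition}

Since $B$ satisfies $N_1$, the space $R_l^\vee$ is the intersection of the spaces $(U^\vee)^{\otimes a}\otimes R_2^\vee\otimes(U^\vee)^{\otimes(l-a-2)}$. By (G1) it suffices to impose the condition for $l=2$. So $\XX$ is the zero set of the quadratic forms $\langle q,x^2\rangle$, with $q\in Q_\Omega$. The origins of the $X_\nu$ give a point $o\in\XX$. We use the same letter for a point and for a vector representing it.

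For ${\bf l}=(l_1,\dots,l_a)$, put $R_{\bf l}=R_{l_1}\otimes\dots\otimes R_{l_a}$. This is a space of sections on $X^a$. Given $y=(x_1,\dots,x_a)\in\XX^a$ and $f\in (W\otimes R_{\bf l})_\Omega$, we define $f(y)\in W_\Omega$ by contracting with the non-zero vector $x_1^{l_1}\otimes\dots\otimes x_a^{l_a}$. This evaluation commutes with products, with linear maps in $W$, with restriction to diagonals and with substitution of the origin. Consequently, identities between vector-valued sections on $X^a$ remain true at points of $\XX^a$. By (G3), for each $y$ and ${\bf l}$ some element of $(R_{\bf l})_\Omega$ is non-zero at $y$.

\subsection*{\bf The group law.}
A vector $\psi\in\ZZ^a$ defines a homomorphism $X^a\to X$. Let $\I_\psi$ be the ideal sheaf of its kernel, and let $J_{\psi,{\bf l}}\subset R_{\bf l}$ be the space of sections vanishing on this kernel. We call $\psi$ a \emph{relation} for $y\in\XX^a$ if $(J_{\psi,{\bf l}})_\Omega$ vanishes at $y$ for all ${\bf l}$. Multiplying by sections which are non-zero at $y$, we see that it is enough to check this for ${\bf l}=(l,\dots,l)$ and all large $l$. By (G3), the notion is not affected by inserting or deleting a point with coefficient $0$.

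\begin{lemma}\label{relations}
The relations for $y$ form a subgroup of $\ZZ^a$. The vector $(1,-1)$ is a relation for $(x,x')$ if and only if $x=x'$.
\end{lemma}

\begin{proof}
If $(1,-1)$ is a relation, then $x\otimes x'$ is symmetric, so the two points coincide. The converse is clear. It is also clear that $0$ is a relation, and that the negative of a relation is a relation.

Let $\psi_1,\psi_2$ be linearly independent relations. Then $\Psi=(\psi_1,\psi_2):X^a\to X^2$ is surjective, and $\I_{\psi_1}\cap\I_{\psi_2}=\Psi^*(\mathfrak m_0\boxtimes\mathfrak m_0)$. The sheaf $(\mathfrak m_0\otimes B)^{\boxtimes 2}$ is $IT_0$. The line bundle $(B^l)^{\boxtimes a}\otimes\Psi^*(B\boxtimes B)^{-1}$ is ample once $l$ exceeds the eigenvalues of the integer matrix $\Psi^t\Psi$, a condition independent of $\nu$. For such $l$, Lemma \ref{pullback} gives
$$H^1((\I_{\psi_1}\cap\I_{\psi_2})\otimes (B^l)^{\boxtimes a})=0.$$
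Since $\I_{\psi_1+\psi_2}\subset\I_{\psi_1}+\I_{\psi_2}$, we obtain $J_{\psi_1+\psi_2,{\bf l}}\subset J_{\psi_1,{\bf l}}+J_{\psi_2,{\bf l}}$ for ${\bf l}=(l,\dots,l)$. By (G1), $\psi_1+\psi_2$ is a relation.

Finally suppose that $\psi_1,\psi_2$ are dependent and that $\psi_1$, $\psi_2$, $\psi_1+\psi_2$ are non-zero. Append the point $o$ to $y$. The last basis vector $\eta$ of $\ZZ^{a+1}$ is a relation. The previous case shows successively that $\psi_1+\eta$, $\psi_1+\eta+\psi_2$ and $\psi_1+\psi_2$ are relations.
\end{proof}

By the lemma, $\XX$ injects into the abelian group obtained from the free abelian group on $\XX$ by dividing by the relations. In this group $o=0$, and $\sum n_ix_i=0$ holds exactly when $(n_i)$ is a relation for $(x_i)$. All sums below are taken in this group. We do not claim that $\XX$ is closed under addition, but the next lemma will be enough.

\begin{lemma}\label{addition}
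Let $f,f':T\to\XX$ be morphisms from an irreducible variety. Assume that at some point $t_0$ either $f(t_0)=f'(t_0)$ or $f'(t_0)=o$. Then $f+f'$ and $f-f'$ are morphisms $T\to\XX$, and
$$(f+f')^*\OO(1)\otimes (f-f')^*\OO(1)\cong f^*\OO(2)\otimes f'^*\OO(2).$$
\end{lemma}

\begin{proof}
We use the isogeny $\xi(x,y)=(x+y,x-y)$ of $X^2$, as in \cite{mumford}. Since $B$ is symmetric, $\xi^*(B\boxtimes B)\cong B^2\boxtimes B^2$. The pullback map $U\otimes U\to R_{2,2}$ is an element $\Xi\in U^\vee\otimes U^\vee\otimes R_{2,2}$. Apply Lemma \ref{pullback} to $\xi$, the $IT_0$ sheaf $M_{B\boxtimes B}\otimes(B\boxtimes B)$ and $L=B\boxtimes B$. It shows that $U\otimes U\otimes R_{3,3}\to R_{5,5}$ is surjective. For $x,y\in\XX$ the vector $\Xi(x,y)\otimes x^3\otimes y^3$ is thus the image of $x^5\otimes y^5$ under an injective map. Hence $w=\Xi(x,y)$ is non-zero.

The section $\Xi\otimes\Xi$ is invariant under the exchange of the first and third factors $U^\vee$, and therefore so is $w\otimes w$. Contracting, we get
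$$\langle w,u\otimes u'\rangle\, w=w(\,\cdot\,,u')\otimes w(u,\,\cdot\,)\qquad\text{for } u,u'\in U_\Omega.$$
So $w$ is a product $z\otimes z'$ of elements of $(U^\vee)_\Omega$ if and only if $\langle w,u\otimes u'\rangle\ne 0$ for some $u,u'$. This is an open condition. It holds for $y=o$, where $w$ is proportional to $x\otimes x$. It also holds for $y=x$, because the restriction of $\Xi$ to the diagonal has the form $\Xi'\otimes o$.

The tensors $\Xi(f(t),f'(t))$ define a morphism from $T$ to a finite-dimensional projective space, under which $\OO(1)$ pulls back to $f^*\OO(2)\otimes f'^*\OO(2)$. They are products on a dense open subset of $T$. The morphism therefore factors through a Segre variety $\PP(\Pi)\times\PP(\Pi')$.

It remains to see that $\Xi(x,y)=z\otimes z'$ implies $z,z'\in\XX$, $z=x+y$ and $z'=x-y$. Let $W\subset R_{l,l_1,l_2}^\vee$ be the annihilator of $J_{(1,-1,-1),(l,l_1,l_2)}$. On $X^2$ the section $\Xi(x,y)^{\otimes l}\otimes x^{l_1}\otimes y^{l_2}$ takes values in $W\otimes (U^\vee)^{\otimes l}$, after reordering the factors. Evaluate it at the given points of $\XX$ and contract away the factor $z'^l$. We get $z^l\otimes x^{l_1}\otimes y^{l_2}\in W_\Omega$. For $l_1=l_2=0$ this says that $z\in\XX$, and in general it says that $z-x-y=0$. The argument for $z'$ is the same.
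\end{proof}

\subsection*{\bf Torsion points and curves.}
The hypothesis $\delta(A_\nu)\ge e$ enters only through the next lemma.

\begin{lemma}\label{torsion}
Let $z_1,\dots,z_b\in\XX$ be linearly independent torsion points. Every curve $C\subset\XX$ contained in their linear span has degree at least $4e$.
\end{lemma}

\begin{proof}
Choose $n\ge 1$ with $nz_i=0$ for all $i$, and put $z=(z_1,\dots,z_b)$. Let $X_n$ be the $n$-torsion subgroup of $X$, let $\Gamma=(X_n)^b$, and let $O$ be the algebra of functions on $\Gamma$. Representing each point of $X_n$ by a vector in $U^\vee$, we get restriction maps $\rho:R_{\bf l}\to O$ compatible with products.

\smallskip
\noindent
\emph{Claim. After rescaling the vectors $z_i$, there is a homomorphism of $\Omega$-algebras $\mu:O_\Omega\to\Omega$ such that $f(z)=\mu(\rho f)$ for all ${\bf l}$ and all $f\in(R_{\bf l})_\Omega$.}

\smallskip
Apply Lemma \ref{pullback} to multiplication by $n$ and to $\mathfrak m_0\otimes B$. It shows that $R_l$ surjects onto the functions on $X_n$ for $l>n^2$. So if all $l_i>n^2$, then $\rho:R_{\bf l}\to O$ is surjective, and its kernel is the sum of the spaces $J_{\psi,{\bf l}}$ attached to the relations $nz_i=0$. Evaluation at $z$ thus factors as $\mu_{\bf l}\circ\rho$, with $\mu_{\bf l}:O_\Omega\to\Omega$ linear and non-zero, and
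$$\mu_{{\bf l}+{\bf l}'}(ff')=\mu_{\bf l}(f)\,\mu_{{\bf l}'}(f').$$
Put $\kappa_{\bf l}=\mu_{\bf l}(1)$. From $\mu_{\bf l}(f)^2=\kappa_{\bf l}\,\mu_{\bf l}(f^2)$ we get $\kappa_{\bf l}\ne 0$. From $\kappa_{{\bf l}'}\mu_{\bf l}=\kappa_{\bf l}\mu_{{\bf l}'}$ we see that $\mu=\mu_{\bf l}/\kappa_{\bf l}$ is independent of ${\bf l}$, and it is then multiplicative. The map ${\bf l}\mapsto\kappa_{\bf l}$ extends to a character of $\ZZ^b$, which becomes trivial after rescaling the $z_i$. This proves the Claim when all $l_i>n^2$. For other ${\bf l}$, multiply $f$ by a section of large multidegree which restricts to $1$.

\smallskip
For each $\nu$ choose $b^2$ general elements $q_a\in Q_\nu$. Since $\Gamma_\nu$ is finite, we may assume that for every $\gamma=(\gamma_1,\dots,\gamma_b)\in\Gamma_\nu$ the quadratic forms $q_a(\sum t_i\gamma_i)$ in $t_1,\dots,t_b$ span all the forms $q(\sum t_i\gamma_i)$ with $q\in Q_\nu$. If the $\gamma_i$ are independent, these forms cut out the intersection of $X_\nu$ with the span of the $\gamma_i$. Their coefficients form a finite list $\theta$ of elements of $O$. By the Claim, $\mu(\theta)$ is the list of coefficients of the forms $q_a(\sum t_iz_i)$, and these forms vanish on $C$.

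Consider the tuples of $b^2$ quadratic forms on $\PP^{b-1}$ which vanish on the support of some effective $1$-cycle of degree $\deg C$. Since the Chow variety is projective, they form a closed set, defined by polynomials $F_1,\dots,F_v$ with rational coefficients. Thus $\mu(F_i(\theta))=0$ for all $i$.

Let $\chi\in O$ be the characteristic function of the linearly dependent tuples $\gamma$. Then $\chi\cdot\rho$ vanishes on $\Lambda^bU\subset R_{1,\dots,1}$. By (G3) some $f\in(\Lambda^bU)_\Omega$ has $f(z)\ne 0$, so $\mu(\chi)=0$.

Suppose that $\deg C<4e$. No $X_\nu$ contains a curve of $B_\nu$-degree less than $4e$. Hence $\chi,F_1(\theta),\dots,F_v(\theta)$ have no common zero on any $\Gamma_\nu$, and they generate the unit ideal of $\prod_\nu O_\nu$. Applying $\mu$ gives $1=0$.
\end{proof}

\begin{proposition}\label{curves}
Every curve in $\XX$ has degree at least $4e$.
\end{proposition}

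\begin{proof}
Let $C\subset\XX$ be a curve of minimal degree, and let $y\in C$. By Lemma \ref{addition}, the maps $x\mapsto x\pm y$ are injective morphisms $C\to\XX$ whose degrees add up to $2\deg C$. Both images thus have degree $\deg C$, and we may assume that $o\in C$. Choose $\tilde o\in\tilde C$ over $o$.

By Lemma \ref{addition} and induction on $a$, the sum map $\tilde C^a\to\XX$ is a morphism. It descends to the symmetric product, giving $\sigma_a:\tilde C^{(a)}\to\XX$.

Every morphism $f:\PP^1\to\XX$ is constant. Indeed $(t,t')\mapsto f(t)-f(t')$ is a morphism on $\PP^1\times\PP^1$, and it is constant because it contracts the diagonal. Therefore $\sigma_a$ is constant on linear systems. For large $a$ the Abel map is a projective bundle, so $\sigma_a$ descends to a morphism ${\rm Pic}^a(\tilde C)\to\XX$. Its image contains $C$.

If $nD$ is linearly equivalent to $na\tilde o$, then $n\sigma_a(D)=\sigma_{na}(nD)=0$. As $n$ varies, the classes of such divisors $D$ are dense in ${\rm Pic}^a(\tilde C)$. So the linear span of the image has a basis consisting of torsion points, and Lemma \ref{torsion} applies.
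\end{proof}

\subsection*{\bf Proof of Theorem \ref{null}.}
The inclusion of $U$ in the $i$-th factor of $P$ is an element of $\cP(U^\vee)$. Let $x_i\in(U^\vee)_\Omega$ be its class. Then $x_i^l\in(R_l^\vee)_\Omega$ for all $l$, and $f(x_1,\dots,x_s)=\phi(f)$ for multihomogeneous $f\in\cP$. Recall that $\phi(\Delta)\ne 0$, and that $\Delta$ has positive degree in each variable and vanishes on the diagonals. Hence $x_1,\dots,x_s$ are non-zero and define distinct points of $\XX$.

The antisymmetrization of $x_{i_1}^j\otimes\dots\otimes x_{i_h}^j$ is represented by a tensor with coefficients in $D_hP$. It is null because $\phi({\mathcal D})=0$. By (G3), the span $\Pi_j$ of the $x_i^j$ has dimension less than $h$. The same is then true of the span $\Pi$ of the $x_i$. Consider
$$Z=\{x\in\XX\cap\PP(\Pi)~|~x^j\in\Pi_j\}.$$
This set is defined by forms of degree at most $j$ in a projective space of dimension at most $h-2$. It contains $s>j^{h-2}$ points, so by B\'ezout's theorem it is infinite. Let $C\subset Z$ be a curve. Its Hilbert function satisfies $H_C(j)\le\dim\Pi_j<h$.

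On the other hand $\deg C\ge 4e$ by Proposition \ref{curves}. A general hyperplane section of $C$ therefore imposes at least $4e$ conditions on forms of each degree $i\ge 4e$. Thus $H_C(i)-H_C(i-1)\ge 4e$ for these $i$, and $H_C(j)\ge 4e(j-4e)=h$. This contradiction proves the theorem. \qed

\section{\bf Koszul cycles and syzygies of abelian varieties}

We can now prove the main result.

\begin{theorem}\label{main}
For every $e\ge 1$ and $\varepsilon>0$ there is $k_0(e,\varepsilon)$ such that, if $\delta(A)\ge e$ and $k\ge k_0(e,\varepsilon)$, then $A^k$ satisfies $N_p$ for all $p\le(e-\varepsilon)k$.
\end{theorem}

We return to a single pair $(X,A)$ with $\delta(A)\ge e$. Fix $j>4e$, and let $c,h,s$ be as in (\ref{constants}). Let $N$ be given by Theorem \ref{null}, and then $r,\ell_0$ by Lemma \ref{alternating}. All these numbers depend only on $e$ and $j$.

\subsection*{\bf Koszul cycles of low degree.}
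Put $\cR=\bigoplus_{q\geq 0} V_q$, and consider the Koszul complex $K(k)=\Lambda^\bullet V_k\otimes\cR$. For $w\in V_k$ we write $[w]$ for the corresponding element of $\Lambda^1V_k$. The differential is the $\cR$-linear derivation with $\partial[w]=w$. The elements of $\Lambda^nV_k\otimes V_q$ killed by $\partial$ will be called \emph{$n$-cycles of degree $q$}. They form the space $H^0(\Lambda^nM_k\otimes A^q)$. In particular $G_k$ is the space of $1$-cycles of degree $4$.

A \emph{block} in $\Lambda^hV_{c\ell}$ is an element of the form
$$[fu_1]\wedge\dots\wedge[fu_h],\qquad f\in V_{c(\ell-1)},\quad u_1,\dots,u_h\in V_c.$$

\begin{lemma}\label{blocks}
For $\ell\ge\ell_0$ and any $n$, the space $\Lambda^nV_{c\ell}$ is spanned by products of blocks and of fewer than $r$ further elements $[w]$.
\end{lemma}

\begin{proof}
By induction it is enough to show that $\Lambda^rV_{c\ell}$ is spanned by multiples of blocks. An alternating element of $V_{c\ell}^{\otimes r}$ lifts to an alternating element of $(S^\ell V_c)^{\otimes r}$. By Lemma \ref{alternating} and Theorem \ref{null}, it therefore lies in $D_h$. Now the image of $\det(u_a^{(b)})\cdot(f_1\otimes\dots\otimes f_h)$ in $\Lambda^hV_{c\ell}$ is
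$$\sum_{\sigma}[f_{\sigma(1)}u_1]\wedge\dots\wedge[f_{\sigma(h)}u_h],$$
the sum being over all permutations. This is the polarization of a block with respect to $f$, hence a linear combination of blocks.
\end{proof}

\begin{proposition}\label{cycles}
Let $\ell\ge\max(\ell_0,1)$ and $n\ge 1$, and put
$$t=\lfloor (c+4)n/h\rfloor+4r.$$
For every $n$-cycle $z$ of $K(c\ell)$, the space $V_{cn(\ell+1)}\cdot z$ lies in the $\cR$-module generated by the $n$-cycles of degree at most $t$.
\end{proposition}

\begin{proof}
Fix $0\ne u\in V_c$ and put $v=u^\ell$. Let $\vartheta$ be the $\cR$-algebra endomorphism of $K(c\ell)$ defined by $\vartheta[w]=v[w]-w[v]$. For $y\in\Lambda^nV_{c\ell}\otimes\cR$ we have
$$\vartheta(y)=v^ny-v^{n-1}[v]\wedge\partial y,$$
and so $\vartheta(z)=v^nz$. Each $\vartheta[w]$ is a $1$-cycle. By Lemma \ref{generation}(b) it is an $\cR$-linear combination of $1$-cycles of degree $4$.

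Next let $\omega=[fu_1]\wedge\dots\wedge[fu_h]$ be a block. The elements $\zeta_i=u[fu_i]-u_i[fu]$ are $1$-cycles, and
$$u\,\vartheta[fu_i]=v\,\zeta_i+u_i\,\vartheta[fu].$$
Since $[fu]\wedge[fu]=0$, a product of $a\ge 1$ of the $\zeta_i$ equals $u^{a-1}$ times an element with coefficients in $V_c$. This element is a cycle because $\cR$ is a domain. Since also $\vartheta[fu]\wedge\vartheta[fu]=0$, it follows that $u^h\vartheta(\omega)$ is an $\cR$-linear combination of cycles of degree at most $c+4$.

Now expand $z$ according to Lemma \ref{blocks}. Each term involves at most $n/h$ blocks and fewer than $r$ other factors. Hence $u^{n(\ell+1)}z=u^n\vartheta(z)$ is an $\cR$-linear combination of cycles of degree at most $t$. As $u$ varies, the powers $u^{n(\ell+1)}$ span $V_{cn(\ell+1)}$.
\end{proof}

\begin{proposition}\label{IT}
Let $n$ and $t$ be as in Proposition \ref{cycles}. There is $k_2=k_2(e,j,n)$ such that $\Lambda^{n+1}M_k\otimes A^{t+2}$ is $IT_0$ for all $k\ge k_2$.
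\end{proposition}

\begin{proof}
Let $\ell_1$ be given by Lemma \ref{descent}. Choose $\ell\ge\ell_0$ such that $k'=c\ell\ge 4\ell_1+4$, and put
$$k_2=cn(\ell+1)+4n+6.$$
For $b\in\{3,4\}$ and $k\ge k'$, the map $S^{\ell_1}V_b\otimes G_{k-b\ell_1}\to G_k$ is surjective by Lemma \ref{generation}(a). By Lemma \ref{descent}, $G_k^{\otimes n}$ is then spanned by the subspaces $u^{\otimes n}\cdot G_{k-b}^{\otimes n}$ with $u\in V_b$. Now let $k\ge k_2$. Since $k-k'\ge 6$ is a sum of $3$'s and $4$'s, we obtain
\begin{equation}\label{span}
G_k^{\otimes n}=\sum_{f\in V_{k-k'}}f^{\otimes n}\cdot G_{k'}^{\otimes n}.
\end{equation}
For $f\in V_{k-k'}$, let $\iota_f:K(k')\to K(k)$ be the $\cR$-algebra map with $\iota_f[w]=[fw]$. It takes cycles to cycles of the same degree.

Consider the exact sequence
$$0\to\Lambda^{n+1}M_k\to\Lambda^{n+1}V_k\otimes\OO_X\to\Lambda^nM_k\otimes A^k\to 0,$$
twisted by $A^{t+2}\otimes\alpha$. The last two terms are $IT_0$, by Theorem \ref{known}(b) and the inequality $k\ge 2n$. So we need only prove the surjectivity of
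$$\partial:\Lambda^{n+1}V_k\otimes H^0(A^{t+2}\otimes\alpha)\to H^0(\Lambda^nM_k\otimes A^{k+t+2}\otimes\alpha).$$
By Lemma \ref{generation}(b) and (\ref{span}), the target is spanned by elements $\iota_f(z)\cdot\sigma$, where $z$ is an $n$-cycle of $K(k')$ of degree $4n$ and $\sigma\in H^0(A^{k+t+2-4n}\otimes\alpha)$. By Theorem \ref{known}(a), $\sigma$ is a sum of multiples of elements of $V_{cn(\ell+1)}$. Proposition \ref{cycles} now shows that the target is spanned by elements $y\cdot\sigma'$, where $y$ is an $n$-cycle of $K(k)$ of some degree $q\le t$ and $\sigma'\in H^0(A^{k+t+2-q}\otimes\alpha)$. By Theorem \ref{known}(a) again, we may assume that $\sigma'=w\sigma''$ with $w\in V_k$. Then $y\cdot\sigma'=\partial([w]\wedge y\cdot\sigma'')$.
\end{proof}

\subsection*{\bf Proof of Theorem \ref{main}.}
We may assume that $\varepsilon<1$. As $j\to\infty$, the ratio $h/(c+4)=e(j-4e)/(j+1)$ tends to $e$. We can therefore choose first $j$ and then $n$, in terms of $e$ and $\varepsilon$ only, so that
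$$\frac{n+1}{t+2}\ge e-\frac{\varepsilon}{2}.$$
Let $k\ge k_2(e,j,n)$. For $1\le i\le p+1$ write $i=a(n+1)+b$ with $0\le b\le n$. Then $\Lambda^iM_k$ is a direct summand of $(\Lambda^{n+1}M_k)^{\otimes a}\otimes M_k^{\otimes b}$. By Proposition \ref{IT} and Theorem \ref{known}(b), the bundle $\Lambda^iM_k\otimes A^q$ is $IT_0$ for all $q>a(t+2)+2b$. So (\ref{criterion}) holds for $L=A^k$ as soon as
$$k>\frac{p+1}{e-\varepsilon/2}+2n.$$
For $p\le(e-\varepsilon)k$, this inequality holds once $k$ exceeds a constant depending only on $e$ and $\varepsilon$. \qed

\subsection*{\bf The conjecture on the $M$-regularity index.}

\begin{corollary}
(a) If $m(A)\ge m$ and $k\ge k_0(m+1,\varepsilon)$, then $A^k$ satisfies $N_p$ for $p\le(m+1-\varepsilon)k$.

\noindent
(b) For every positive integer $C$ there is $k_1(C)$ such that, if $m(A)\ge m$, $k\ge k_1(C)$ and $m\le Ck$, then $A^k$ satisfies $N_p$ for $p\le k+m-3$.

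\noindent
(c) If $X$ has no non-zero abelian subvariety of dimension less than $e$ and $k\ge k_0(e,\varepsilon)$, then $A^k$ satisfies $N_p$ for $p\le(e-\varepsilon)k$.
\end{corollary}

\begin{proof}
Parts (a) and (c) follow from Theorem \ref{main} and Proposition \ref{degrees}. For (b), let $k_1(C)$ be the maximum of $3$ and the numbers $k_0(e,1/2)$ with $e\le C+2$. The case $m=0$ is Pareschi's theorem. If $1\le m\le C$, apply (a) and note that $(m+\frac12)k\ge k+m$. If $m>C$, then $\delta(A)\ge C+2$, and $(C+\frac32)k\ge k+m$.
\end{proof}

Two questions are left open. One is the conjecture of Pareschi and Popa for the remaining values of $k$, the extreme case being property $N_m$ for $A^3$. The other is whether the error term in (a) can be removed. By Proposition \ref{sharp}, applied to elliptic curves, the best possible statement would be that $m(A)\ge m$ implies $N_p$ for $p\le (m+1)k-3$.

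\end{document}
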